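\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,a4wide,hyperref}
\numberwithin{equation}{section}

\newcommand{\Cp}{\mathbb{C}_p}
\newcommand{\IQ}{\mathbb{Q}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\IN}{\mathbb{N}}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\IP}{\mathbb{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fL}{\mathfrak{L}}
\newcommand{\up}[1]{{}^{*}#1}
\DeclareMathOperator{\Val}{Val}
\DeclareMathOperator{\scl}{sc}
\DeclareMathOperator{\trop}{trop}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\End}{End}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

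\begin{document}
\title{Mordell--Lang jumping loci are $p$-adically nowhere dense}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A\to S$ be an abelian scheme over a smooth variety over $\Cp$, let $X\subset A$ be a closed subvariety and let $\Gamma$ be a finitely generated group of sections. We prove that the parameters at which $X$ acquires a new point of the division hull of $\Gamma$ form a nowhere dense subset of $S(\Cp)$. There is no hypothesis on the dimensions or on the reduction of $A$. For torsion points we prove a Tate--Voloch inequality which is locally uniform on a dense open subset of the base, and we show by an example that it need not be locally uniform everywhere. As an application, the curves of genus $g\geq 3$ with a non-trivial torsion packet are nowhere dense in $M_g(\Cp)$.
\end{abstract}

\maketitle

\section{Introduction}
The Manin--Mumford conjecture, proved by Raynaud \cite{Ray}, states that the Zariski closure of a set of torsion points on an abelian variety in characteristic $0$ is a finite union of torsion cosets. By work of Faltings \cite{Fal} and Hindry \cite{Hin}, a similar description holds for the division points of a finitely generated subgroup. When the abelian variety and a subvariety move in a family, the set of such points on the subvariety jumps along a countable union of proper subvarieties of the base. If the total space of the subvariety has dimension less than that of the abelian fibres, the jumps of the torsion are the subject of the relative Manin--Mumford theorem of Gao and Habegger \cite{GH}. In larger dimension jumps are to be expected, and over $\mathbb{C}$ they can be dense in the analytic topology, as happens already for a section of an elliptic surface (see \cite{Zan}).

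Over $\Cp$ one expects the opposite. Maulik and Poonen \cite{MP} proved that the jumping locus of the Picard number is $p$-adically nowhere dense in families with good reduction, and Lawrence and Zannier \cite{LZ} showed that torsion values of different orders of a \emph{section} keep away from each other. For subvarieties with fibres of positive dimension the problem is tied to the conjecture of Tate and Voloch \cite{TV}, according to which torsion points off a subvariety stay at a positive distance from it. Scanlon \cite{Sca1,Sca2} proved this when the ambient group is defined over $\overline{\IQ}_p$, and Corpet \cite{Cor} gave another proof. These proofs use the Galois action on torsion points. They give no control as the fibre moves, since every ball in the base contains points with arbitrarily large fields of definition.

Here we solve the nowhere density problem in general. Let $S$ be a smooth connected variety over $\Cp$, let $A\to S$ be an abelian scheme and let $\Gamma\subset A(S)$ be a finitely generated subgroup. A \emph{division multisection} is a connected component of $[N]^{-1}(\gamma(S))$ for some $N\geq1$ and $\gamma\in\Gamma$. It is finite \'etale over $S$. When $\gamma=0$ we call it a \emph{torsion multisection}. For a closed subvariety $X\subset A$, the \emph{jumping locus} is
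$$\Sigma(X,\Gamma):=\{s\in S(\Cp)\mid D_s\cap X_s\neq\emptyset\text{ for some division multisection }D\not\subset X\}.$$

\begin{theorem}\label{thm:main}
The set $\Sigma(X,\Gamma)$ is nowhere dense in $S(\Cp)$ for the $p$-adic topology.
\end{theorem}

For torsion points we also bound the distance to $X$. Suppose that $S$ is affine, embed $A$ in $\IP^M\times S$ and let $f_1,\dots,f_e$ be forms of equal degree over $\cO(S)$ which cut out $X$. Put $d(P,X):=\max_i|f_i(P)|_p$, where the homogeneous coordinates of $P$ are scaled to have maximum norm $1$.

\begin{theorem}\label{thm:TV}
There is a dense open subset of $S(\Cp)$ each point of which has a neighbourhood $U$ with the following property. For some $\varepsilon>0$, every torsion point $P$ lying over $U$ with $d(P,X)<\varepsilon$ belongs to a torsion multisection contained in $X$.
\end{theorem}

If $S$ is a point, this is the Tate--Voloch statement for an arbitrary abelian variety over $\Cp$. The fibrewise statement does not simply spread out to neighbourhoods, and the dense open set is needed:

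\begin{prop}\label{prop:example}
For odd $p$ there are a curve $S$, an abelian scheme $A\to S$ of relative dimension two and a family of curves $X\subset A$ such that $\Sigma(X,0)$ accumulates at a point of good ordinary reduction.
\end{prop}

The proofs use no Galois action. We take division points $P_n$ over parameters $s_n\to s$ and show that, for $s$ outside a meagre set, any limit of the $P_n$ in an ultrapower of $\Cp$ has a coset as its Zariski closure (Theorem \ref{thm:cosets}). To do so we pass to compatible systems of $p$-power roots. These depend only on the reduction of the fibre and can be read in characteristic $p$. The main step, Proposition \ref{prop:scales}, splits such a system into pieces living at widely separated powers of Frobenius.

Several of the tools come from earlier work. Ultrapowers were applied to the Tate--Voloch conjecture by Hrushovski and by Scanlon \cite{Sca1}, and tilting was applied to questions of this kind by Xie \cite{Xie} and Qiu \cite{Qiu}. The invariance of the universal cover under deformation is taken from \cite{Kat,SW}. Our sums of Frobenius translates are reminiscent of the $F$-sets of Moosa and Scanlon \cite{MS}, and the choice of $s$ rests on Fort's argument for generic continuity \cite{For}. The only Diophantine input is Raynaud's theorem.

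Section \ref{sec:applications} gives consequences for curves, among them the following.

\begin{corollary}\label{cor:packets}
Let $g\geq3$. The curves possessing two distinct points whose difference is torsion in the Jacobian form a nowhere dense subset of $M_g(\Cp)$.
\end{corollary}

\section{Division points in $p$-adic families}
\subsection{Setting and notation}\label{ss:notation}
We write $C=\Cp$, with valuation $v$ normalized by $v(p)=1$, valuation ring $O$ and residue field $k=\overline{\mathbb{F}}_p$, and we put $W=W(k)$. Fix a homomorphism $\IQ\to C^\times$, $a\mapsto p^a$, sending $1$ to $p$. Let $L$ be the tilt of $C$, with valuation ring $O_L$ and multiplicative map $\sharp:L\to C$. The field $L$ is complete and algebraically closed of characteristic $p$. It has a countable dense subset, its value group is $\IQ$, and it contains its residue field $k$. We put $t^a:=(p^{a/p^j})_j\in L$. The map $\sharp$ induces $O_L/t\cong O/p$ and satisfies
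\begin{equation}\label{eq:sharp}
v\big((x+y)^\sharp-x^\sharp-y^\sharp\big)\geq 1+\min(v(x),v(y)).
\end{equation}
Group laws are written additively. For a commutative group $H$ we put $\widetilde H:=\varprojlim_{[p]}H$ and write its elements as $(h_j)_{j\geq0}$ with $ph_{j+1}=h_j$.

A subset of $S(C)$ is \emph{residual} if it contains a countable intersection of dense open sets. This can be checked locally, residual sets are dense by Baire's theorem, and the complement of a proper closed subvariety is residual. The formation of $\Sigma(X,\Gamma)$ commutes with restriction to Zariski open subsets and with pullback to connected finite \'etale covers. We may therefore assume that $S$ is affine and that $A[N_0]$ and $A^\vee[N_0]$ are constant for some $N_0\geq3$ prime to $p$.

Fix a non-principal ultrafilter on $\IN$. The words ``almost all'' and ``limit'' refer to it, except that $s_n\to s$ in $S(C)$ means ordinary convergence. We write $\up{Y}$ for the ultrapower of a set $Y$. An element of $\up{\IQ}$ is \emph{finite} if its absolute value is bounded by an integer, and it then has a standard part in $\IR$. It is \emph{infinitesimal} if this standard part is $0$. For $m,m'\in\up{\IN}$ we write $m\gg m'$ if $m-m'$ exceeds every integer.

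Let $\widehat C$ be the ring of bounded sequences in $C$ modulo those with limit $0$. It is a complete real-valued extension field of $C$, whose valuation ring we denote by $\widehat O$. A sequence of $C$-points of a quasi-compact rigid space has a limit which is a $\widehat C$-point: almost all terms lie in one affinoid, and one evaluates functions term by term. These limits commute with morphisms. The \emph{Zariski closure} of a $\widehat C$-point of a variety over $C$ is the closure of the image of $\Spec\widehat C$.

\subsection{Passage to characteristic $p$}\label{ss:tilt}
Until the end of \S\ref{ss:limits} we suppose that $A$ is principally polarized. We use uniformization in families, in the following form (\cite[Chapters III and IV]{FC}, \cite[\S1]{BL}). Every point of $S(C)$ has a closed polydisc $U$ as a neighbourhood, over which there exist:
\begin{itemize}
\item an extension $\cE$ of a formal abelian scheme by the $p$-adic completion of a split torus $T=\mathbb{G}_m^r$, defined over the standard formal model of $U$;
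\item an \'etale surjective homomorphism $\epsilon:E\to A|_U$, where $E$ is the pushout of the generic fibre of $\cE$ along the inclusion of the unit torus in $T$.
\end{itemize}
The valuation on $T$ extends to a homomorphism $\trop:E_s(C)\to\IQ^r$ with kernel $\cE_s(O)$. The kernel of $\epsilon$ is generated by $r$ sections whose images under $\trop$ span $\IQ^r$.

These data are pulled back from the complete local ring of a toroidal compactification of the Siegel moduli space at a $k$-point. The maximal ideal of that ring maps to topologically nilpotent functions on $U$. Hence there are $\varpi=p^c$ with $0<c\leq 1$ and a semiabelian variety $G$ over $k$, with torus $T$, such that $\cE$ modulo $\varpi$ is the constant family $G$.

Writing $p^a\in T(C)$ and $t^a\in T(L)$ for $a\in\IQ^r$, we have
\begin{equation}\label{eq:split}
E_s(C)=p^{\IQ^r}\oplus\cE_s(O).
\end{equation}
After shrinking $U$, we lift generators of $\Gamma$ to sections of $E$ and add generators of $\ker\epsilon$ to the list. We may assume that $\trop$ is constant on each of these sections. Their second components in \eqref{eq:split} are then sections $u_1,\dots,u_l$ of the generic fibre of $\cE$.

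For $s\in U$ and any $p$-adically complete $O$-algebra $\Omega$, reduction is an isomorphism
\begin{equation}\label{eq:cover}
\widetilde\cE_s(\Omega)\xrightarrow{\ \sim\ }\widetilde G(\Omega/\varpi),
\end{equation}
functorial in $\Omega$. Indeed, $\cE_s(\Omega/p^n)\to G(\Omega/\varpi)$ is surjective by smoothness and its kernel is killed by a power of $p$ (\cite[\S1.1]{Kat}; compare \cite[\S3.1]{SW}). For the same reason $\widetilde G(O_L)\cong\widetilde G(O_L/t^c)=\widetilde G(O/\varpi)$.

Choose a model of $G$ over a finite field $\mathbb{F}_q$ over which $T$ is split, and let $\Phi$ be its Frobenius endomorphism. It is bijective on $G(L)$, and $\Phi t^a=t^{qa}$. We have $G(O_L)=G(k)\oplus\cF$, where $\cF$ is the kernel of reduction. For $x\in\cF$ let $\nu(x)$ be the least valuation of a system of local parameters at the origin, evaluated at $x$. Then $\nu(x\pm y)\geq\min(\nu(x),\nu(y))$ and $\nu(\Phi x)=q\nu(x)$. On the formal group of $G$, the map $[p]$ factors through the relative Frobenius, and some $\Phi^h$ factors through $[p]$. So $[p]$ is bijective on $\cF$ and
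$$p\,\nu(x)\leq\nu(px)\leq q^h\nu(x).$$
Thus $\cF$ is a separable $\IQ_p$-Banach space, in which the sets $\{\nu\geq\delta\}$ for real $\delta>0$ are bounded and form a basis of neighbourhoods of $0$. We obtain
\begin{equation}\label{eq:tilt}
\widetilde\cE_s(O)\cong\widetilde G(k)\oplus\cF,
\end{equation}
where the system $(Q_j)$ corresponding to $(\zeta,x)$ is characterized by $Q_j=\zeta_j+p^{-j}x$ in $G(O/\varpi)$. We call $x$ its \emph{formal part}. The right-hand side of \eqref{eq:tilt} does not depend on $s$.

Let $V_s\subset\cF$ be the $\IQ_p[\Phi]$-module generated by the formal parts of all systems with $Q_0\in\sum_i\IZ u_i(s)$.

\begin{lemma}\label{lem:generic}
Each $V_s$ has finite dimension over $\IQ_p$, and $\Phi V_s=V_s$. For $s$ in a residual subset of $U$, every sequence $s_n\to s$ has the following properties.
\begin{enumerate}[(a)]
\item Every bounded sequence $x_n\in V_{s_n}$ has a limit in $V_s$.
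\item Let $x\in V_s$ and $b\in\IQ^r$, and let $Z\subset G$ be a closed subvariety over $k$ with $x+t^b\in Z(L)$. Then $x$ is the limit of elements $x_n\in V_{s_n}$ with $x_n+t^b\in Z(L)$ for almost all $n$.
\end{enumerate}
\end{lemma}
\begin{proof}
The endomorphism $\Phi$ satisfies a monic polynomial over $\IZ$, say of degree $d$. Choose a basis of the Tate module of $\cE_s$ and one system above each $u_i(s)$. Their formal parts, and the images of these under $\Phi,\dots,\Phi^{d-1}$, span $V_s$. So $\dim V_s$ is bounded, and $\Phi V_s=V_s$ because $\Phi$ is injective.

Let $s_n\to s$. For fixed $j\geq1$, the $j$-th terms of the chosen systems extend near $s$ to sections of the finite \'etale covers $\cE[p^j]$ and $[p^j]^{-1}(u_i)$ of $U$. These sections are constant modulo $\varpi$ near $s$. For large $n$ we complete their values at $s_n$ to a basis of the Tate module and to systems above the $u_i(s_n)$. Corresponding formal parts at $s_n$ and at $s$ then differ by elements with $\nu\geq p^jc$. Letting $j$ grow slowly with $n$, we get spanning tuples of $V_{s_n}$ which converge to a spanning tuple of $V_s$.

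Therefore $\dim V_s$ is lower semicontinuous. Being bounded, it is locally constant on a dense open set $U'\subset U$. If $s\in U'$, there are bases of $V_{s_n}$ converging to a basis of $V_s$. A bounded sequence has bounded coordinates in these bases, and (a) follows.

Fix a countable basis for the topology of $\cF$ consisting of closed balls $\mathfrak B$. By (a), each set
$$\{s\in U'\mid x+t^b\in Z(L)\text{ for some }x\in V_s\cap\mathfrak B\}$$
is closed in $U'$, so its boundary is nowhere dense. Since $k$ is countable, there are countably many triples $(Z,b,\mathfrak B)$. If $s\in U'$ lies on none of the boundaries, we obtain (b) by letting $\mathfrak B$ shrink to $x$.
\end{proof}

\subsection{Separating the Frobenius scales}\label{ss:scales}
Fix $s$ as in Lemma \ref{lem:generic} and a sequence $s_n\to s$. Let $\mathbf V\subset\up{\cF}$ be the ultraproduct of the $V_{s_n}$.

For $z\in G(\up{L})$, let $Z(z)\subset G$ be its Zariski closure over $k$ and let $k(z)\subset\up{L}$ be its residue field. Put $\Val(z):=v(k(z)^\times)\subset\up{\IQ}$. We call a field $K$ with $k\subset K\subset\up{L}$ \emph{flat} if all its non-zero elements have infinitesimal valuation, and we call $z$ flat if $k(z)$ is. Algebraic extensions of flat fields are flat. Every flat field lies in the valuation ring
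$$\mathfrak O:=\{x\in\up{L}\mid v(x)>-\delta\text{ for all rational }\delta>0\}.$$

For $m\in\up{\IN}$, the map $\Phi^m$ on $G(\up{L})$ is induced by the automorphism $x\mapsto x^{q^m}$ of $\up{L}$, which preserves $k$. Hence $\Val(\Phi^mz)=q^m\Val(z)$. A subvariety $Z\subset G$ has a finite orbit under $\Phi$, so $\Phi^mZ$ is again a subvariety over $k$, and $Z(\Phi^mz)=\Phi^mZ(z)$.

\begin{lemma}\label{lem:independent}
Let $K$ be flat. Let $y\in G(L)$ have Zariski closure $Z$ over $k$, and let $\mathbf y\in Z(\up{L})$ have limit $y$. Then $Z(\mathbf y)=Z$, the fields $K$ and $k(\mathbf y)$ are linearly disjoint over $k$, and the value group of their compositum lies in $v(K^\times)+\IQ$.
\end{lemma}
\begin{proof}
Let $R$ be the coordinate ring of a non-empty affine open subset of $Z$. For $0\neq b\in R$ we have $b(y)\neq0$, so $v(b(\mathbf y))=v(b(y))\in\IQ$. As $L$ has residue field $k$, every finite-dimensional $k$-subspace of $L$ has a basis whose elements have distinct valuations. So any non-zero element of $K\otimes_kR$ can be written $\sum a_i\otimes b_i$ with $a_i\neq 0$ and with the $v(b_i(y))$ distinct. The terms $a_ib_i(\mathbf y)$ have distinct valuations, since the $v(a_i)$ are infinitesimal. Their sum is thus non-zero, with valuation in $v(K^\times)+\IQ$.
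\end{proof}

\begin{lemma}\label{lem:perturb}
Let $z$ be flat and let $h\in\up{\cF}$ satisfy $\nu(h)\geq1$ and $z+h\in Z(z)$. Then $Z(z+h)=Z(z)$ and $\Val(z+h)=\Val(z)$.
\end{lemma}
\begin{proof}
Both $z$ and $z+h$ are $\mathfrak O$-points of $Z(z)$. They have the same reduction modulo the maximal ideal of $\mathfrak O$, and this reduction lies over the generic point of $Z(z)$. So each non-zero rational function $f$ on $Z(z)$ is defined at $z+h$, and $f(z+h)-f(z)$ lies in that maximal ideal. Since $v(f(z))$ is infinitesimal, $v(f(z+h))=v(f(z))$.
\end{proof}

Let $\Delta\subset\up{\IQ}$ be the $\IQ$-vector space spanned by the elements $q^{-m}$ with $m\in\up{\IN}$.

\begin{prop}\label{prop:scales}
Let $\zeta\in G(\up{k})$, $a\in\Delta^r$ and $x\in\mathbf V$. Let $a_0\in\IQ^r$ be the standard part of $a$. Then there is $w\in\mathbf V$, having a limit in $V_s$, such that the point
$$z=\zeta+t^{a-a_0}+x-w$$
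is flat and $\Val(z)\subset\Delta$.
\end{prop}
\begin{proof}
Grouping exponents at finite distance from one another, write $a-a_0=\sum_{i=1}^Jq^{-m_i}a_i$ with $a_i\in\IQ^r$ and $m_1\gg\dots\gg m_J\gg m_{J+1}:=0$. The \emph{scale} $\scl(w)$ of $w\in\mathbf V$ is the least $m\in\up{\IN}$ with $\nu(\Phi^mw)\geq1$. Given $0\leq j\leq J$ and $w\in\mathbf V$, put
$$z=\zeta+\sum_{i=1}^{j}\Phi^{-m_i}t^{a_i}+x-w,\qquad m=\max(\scl(w),m_{j+1}).$$
Call $(j,w)$ \emph{admissible} if $\Val(z)\subset\Delta$ and $\Phi^mz$ is flat. The pair $(0,x)$ is admissible. Choose an admissible pair for which $j+\dim Z(z)$ is maximal, and let $H\subset G$ be the stabilizer of $Z(z)$.

We first normalize $w$. Choose $h\in\mathbf V\cap H(\up{L})$, term by term, so that $\scl(w-h)$ is minimal. Then $\scl(w-h)\leq\scl(w)$, and hence $\scl(h)\leq m$. Lemma \ref{lem:perturb}, applied to $\Phi^mz$ and $\Phi^mh$, gives $Z(z+h)=Z(z)$ and $\Val(z+h)=\Val(z)$. So $(j,w-h)$ is admissible and maximal, with the same $H$. We may therefore assume that
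\begin{equation}\label{eq:minimal}
\scl(w-h)\geq\scl(w)\quad\text{for all }h\in\mathbf V\cap H(\up{L}).
\end{equation}

If $m$ is finite, then $j=J$ and $w$ is bounded, and Lemma \ref{lem:generic}(a) finishes the proof. Suppose that $m$ is infinite. There are two cases:
\begin{enumerate}[(i)]
\item $m-m_{j+1}$ is finite. Then $j<J$, and we put $j'=j+1$ and $b=q^{m-m_{j+1}}a_{j+1}\in\IQ^r$.
\item $m\gg m_{j+1}$. Then $m=\scl(w)$, and we put $j'=j$ and $b=0$.
\end{enumerate}
By Lemma \ref{lem:generic}(a), $\Phi^mw$ has a limit $y\in V_s$. Let $Y$ be the Zariski closure of $y+t^b$ over $k$. By Lemma \ref{lem:generic}(b) there is $\mathbf y\in\mathbf V$ with limit $y$ and with $\mathbf y+t^b\in Y$. Put $w'=w-\Phi^{-m}\mathbf y$, and let $z'$ and $m'$ be attached to $(j',w')$. Then
$$\Phi^mz'=\Phi^mz+(\mathbf y+t^b).$$
Since $\Phi^mw'$ has limit $0$, we have $m\gg\scl(w')$, and so $m\gg m'$. Lemma \ref{lem:independent} with $K=k(\Phi^mz)$ shows that
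$$\Val(z')\subset\Val(z)+q^{-m}\IQ.$$
It follows that $(j',w')$ is admissible. The same lemma shows that $\Phi^mZ(z')$ is the closure of $\Phi^mZ(z)+Y$, so $\dim Z(z')\geq\dim Z(z)$.

In case (i) this contradicts maximality. In case (ii) maximality forces the dimensions to agree. Here $Y$ is irreducible and contains $0$, because $y$ reduces to $0$. The closure of $\Phi^mZ(z)+Y$ is therefore $\Phi^mZ(z)$ itself, so $Y\subset\Phi^mH$. Thus $h=\Phi^{-m}\mathbf y$ lies in $\mathbf V\cap H(\up{L})$, while $\scl(w-h)<m=\scl(w)$. This contradicts \eqref{eq:minimal}.
\end{proof}

\subsection{Limits of division points}\label{ss:limits}
We now bring flat points back to characteristic $0$. The \'etale part of $G[p^\infty]$ is handled by the next lemma.

\begin{lemma}\label{lem:deck}
Let $Z_j\subset G$, for $j\geq0$, be irreducible closed subvarieties with $pZ_{j+1}=Z_j$. Put
$$\Pi:=\{\tau\in\widetilde G(k)\mid\tau_0=0\text{ and }Z_j+\tau_j=Z_j\text{ for all }j\}.$$
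For any $\zeta,\zeta'\in\varprojlim Z_j(k)$, a positive multiple of $\zeta-\zeta'$ lies in $\Pi$.
\end{lemma}
\begin{proof}
After a translation we may assume $\zeta'=0$. Then $Z_0$ generates a semiabelian subvariety $B$, and a signed sum map $Z_0^n\to B$ is surjective for some $n$. Each $Z_j$ is irreducible, contains $0$ and lies in $[p^j]^{-1}B$, so it lies in $B$.

Let $\Pi_j$ be the stabilizer of $Z_j$ in $B[p^j](k)$ and let $Z_j'$ be the image of $Z_j$ in $B_j=B/\Pi_j$. Let $\beta:B_j\to B$ be induced by $[p^j]$. For $\tau\in B[p^j](k)\setminus\Pi_j$, the set $Z_j\cap(Z_j+\tau)$ is a proper closed subset of $Z_j$. Hence $\beta:Z_j'\to Z_0$ is generically injective, and $k((Z_j')^n)$ is purely inseparable over $k(Z_0^n)$. The signed sum map $(Z_j')^n\to B_j$ is dominant, so $k(B_j)$ embeds in $k((Z_j')^n)$ over $k(B)$. The separable degree of $\beta$, which is $[B[p^j](k):\Pi_j]$, is therefore at most the degree of the algebraic closure of $k(B)$ in $k(Z_0^n)$. This is finite and independent of $j$.

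So a single positive integer kills all the groups $B[p^j](k)/\Pi_j$. Since $\zeta\in\widetilde B(k)$ and $\zeta_0$ is torsion, the lemma follows.
\end{proof}

By \eqref{eq:sharp}, the map $\sharp$ induces a ring homomorphism $\mathfrak O\to\widehat O/\varpi$. If $K$ is flat, a point $\tilde z\in\widetilde G(K)$ thus gives an element of $\widetilde\cE_s(\widehat O)$ through \eqref{eq:cover}. We denote its $0$-th term by $\pi(\tilde z)$. For $\zeta\in\widetilde G(k)$, the point $\pi(\zeta)$ lies in $\cE_s(O)$.

\begin{lemma}\label{lem:closure}
Let $K$ be flat and algebraically closed, and let $\tilde z\in\widetilde G(K)$. Let $T'\subset T$ be a subtorus, and let $u\in T'(\widehat C)$ satisfy $v(\chi(u))\notin\IQ$ for every non-trivial character $\chi$ of $T'$. Then the Zariski closure $Y$ of $\epsilon(u+\pi(\tilde z))$ in $A_s$ is a translate of an abelian subvariety.
\end{lemma}
\begin{proof}
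Put $Z_j=Z(z_j)$. Choose an affine open $G'\subset G$ meeting $Z_0$, and let $\cE'\subset\cE_s$ be the corresponding formal open subscheme. Let $R\subset K$ be the perfect closure of the union of the coordinate rings of the affine varieties $Z_j\cap[p^j]^{-1}G'$. Its set of $k$-points is
$$\Xi=\{\zeta\in\varprojlim Z_j(k)\mid\zeta_0\in G'\}.$$
As $R$ is a domain which is integral over a finitely generated $k$-algebra, no non-zero element of $R$ vanishes on all of $\Xi$.

Let $\Omega=W(R)\widehat\otimes_WO$, so that $\Omega/\varpi=R\otimes_kO/\varpi$. By \eqref{eq:cover}, the point $\tilde z\in\widetilde G(R)$ defines a point $Q\in\cE'(\Omega)$. Since $R$ is perfect, the map $R\to\widehat O/\varpi$ lifts to a map $\Omega\to\widehat O$, and this sends $Q$ to $\pi(\tilde z)$. Likewise each $\zeta\in\Xi$ gives a map $\Omega\to O$ sending $Q$ to $\pi(\zeta)$. Now $\Omega$ is the completion of a free $O$-module. So each of its non-zero elements is a scalar times an element with non-zero image in $R$. It follows that a non-zero element of $\Omega$ has non-zero image in $\widehat O$, of rational valuation, and also has non-zero image under some $\zeta\in\Xi$.

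Let $\cD\subset T'$ be an affinoid polyannulus containing $u$. A function on $\cD\times\cE'$ has an expansion $f=\sum_\chi\chi f_\chi$. At $(u,\pi(\tilde z))$ its non-zero terms have distinct valuations. So $f$ vanishes there if and only if all $f_\chi(Q)$ are zero, that is, if and only if $f$ vanishes on $\cD(C)\times\pi(\Xi)$. Applying this to the equations of the preimages of subvarieties of $A_s$, we find that $Y$ is the Zariski closure of
$$\epsilon\big(\cD(C)+\pi(\Xi)\big).$$

Let $H$ be the stabilizer of $Y$. The set $\cD(C)$ is stable under $T'(O)$, and $\Xi$ is stable under the group $\Pi$ of Lemma \ref{lem:deck}. Hence $E_s\to A_s/H$ kills $\pi(\Pi)$ and $T'(O)$. Being analytic, it kills all of $T'$. By Lemma \ref{lem:deck}, $Y/H$ has a Zariski dense set of points whose differences are torsion. Raynaud's theorem shows that $Y/H$ is a coset. The same then holds for the irreducible variety $Y$.
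\end{proof}

We can now describe limits of division points. In this statement $A$ need not be principally polarized.

\begin{theorem}\label{thm:cosets}
For $s$ in a residual subset of $S(C)$ the following holds. Let $s_n\to s$ and let $P_n\in A_{s_n}(C)$ lie on division multisections. Then the Zariski closure of the limit $P\in A_s(\widehat C)$ of the $P_n$ is a translate of an abelian subvariety of $A_s$.
\end{theorem}
\begin{proof}
Embedding $A$ in $(A\times A^\vee)^4$, we may assume by Zarhin's trick that $A$ is principally polarized. We work over a polydisc $U$ as above and take $s$ as in Lemma \ref{lem:generic}.

Write $P_n=\epsilon(p^{a_n}+Q_n)$ with $a_n\in\IQ^r$ bounded and $Q_n\in\cE_{s_n}(O)$. Choose a system of $p$-power roots of $Q_n$, corresponding under \eqref{eq:tilt} to $(\zeta^{(n)},x_n)$. A positive multiple of $Q_n$ lies in $\sum_i\IZ u_i(s_n)$, so $x_n\in V_{s_n}$. In the ultrapower we obtain a finite vector $a$, a system $\zeta\in\widetilde G(\up{k})$ and an element $x\in\mathbf V$.

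Let $I\subset\up{\IQ}$ be the space of infinitesimals, so that $\IQ\subset\Delta\subset\IQ+I$. Let $I'$ be a complement of $\Delta\cap I$ in $I$, and let $I''$ be a complement of $\IQ+I$ in the space of finite elements. Decompose
$$a=b+b'+b'',\qquad b\in\Delta^r,\quad b'\in(I')^r,\quad b''\in(I'')^r,$$
and let $b_0\in\IQ^r$ be the standard part of $b$. Proposition \ref{prop:scales} gives $w\in\mathbf V$, with limit $w_\infty\in V_s$, such that $z=\zeta_0+t^{b-b_0}+x-w$ is flat and $\Val(z)\subset\Delta$.

The monomials $t^\beta$ with $\beta\in I'$ have infinitesimal valuations which are distinct modulo $\Delta$. So they generate a flat field over $k(z)$. Let $K$ be its algebraic closure, and put $\alpha=b-b_0+b'$ and
$$z_j=\zeta_j+t^{\alpha/p^j}+p^{-j}(x-w).$$
Then $p^jz_j=z+t^{b'}\in G(K)$, and hence $\tilde z=(z_j)$ lies in $\widetilde G(K)$.

Let $Q\in\cE_s(\widehat O)$ be the limit of the $Q_n$. Let $Q'\in\cE_s(O)$ be the $0$-th term of the system corresponding to $(0,w_\infty)$. As $\alpha$ is infinitesimal, $p^\alpha$ defines a point of $T(\widehat O)$. The point $p^\alpha+Q-Q'$ comes with a system of $p$-power roots in $\cE_s(\widehat O)$. Its $j$-th term reduces modulo $\varpi$ to the image of $z_j$, because $p^{-j}w$ and $p^{-j}w_\infty$ agree modulo $t^c$. By \eqref{eq:cover} we get $p^\alpha+Q-Q'=\pi(\tilde z)$. Therefore
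$$P=\epsilon\big(p^{b''}+\pi(\tilde z)\big)+\epsilon\big(p^{b_0}+Q'\big),$$
where the second summand lies in $A_s(C)$.

Let $T'$ be the subtorus cut out by the characters whose pairing with $b''$ is zero. Non-zero elements of $I''$ have irrational standard part. So Lemma \ref{lem:closure} applies with $u=p^{b''}$, and the theorem follows.
\end{proof}

\subsection{Nowhere density}\label{ss:proofs}
After dividing by the abelian subvariety of Theorem \ref{thm:cosets}, we are left with division points whose limit is a $C$-point. These are controlled by compactness. Part (a) of the next lemma is a form of an argument in \cite{MP}.

\begin{lemma}\label{lem:compact}
Let $U$ be a closed polydisc over $C$ and let $M\geq1$.
\begin{enumerate}[(a)]
\item If $\cK\subset\cO(U)^M\setminus\{0\}$ is compact, then the points of $U$ at which some member of $\cK$ vanishes form a nowhere dense set.
\item Let $F:\IZ_p^d\to\cO(U)^M$ be given by a power series whose coefficients tend to $0$. Then its non-zero values lie in $\IQ_p^\times\cK$ for some compact $\cK\subset\cO(U)^M\setminus\{0\}$.
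\end{enumerate}
\end{lemma}
\begin{proof}
(a) The hypothesis is preserved by restriction to a smaller polydisc, so it suffices to find one non-empty open set free of zeros. Cover $\cK$ by finitely many balls $\{\kappa:\|\kappa-\kappa_i\|<\|\kappa_i\|\}$. There is a residue class of $U$ on which $|\kappa_i(s)|=\|\kappa_i\|$ for all $i$, and no member of $\cK$ vanishes there.

(b) The closed $\IQ_p$-span of the coefficients of $F$ has a countable basis $(e_j)$ which is orthonormal for an equivalent norm. Write $F=\sum_jg_je_j$, with $g_j\to0$ in the Tate algebra over $\IQ_p$. The ideal generated by the $g_j$ is closed, and it is generated by $g_1,\dots,g_n$ for some $n$. By the open mapping theorem, $g_j=\sum_{i\leq n}h_{ji}g_i$ with $h_{ji}\to0$ as $j\to\infty$. Hence $F=\sum_{i\leq n}g_iF_i$, where $F_i=e_i+\sum_{j>n}h_{ji}e_j$. We take for $\cK$ the set of all $\sum_ic_iF_i(a)$ with $a\in\IZ_p^d$ and $(c_i)\in\IZ_p^n\setminus p\IZ_p^n$.
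\end{proof}

\begin{lemma}\label{lem:convergent}
Let $f$ be a section of a vector bundle $\cV$ on $A$. For $s$ in a residual subset of $S(C)$ the following holds. Let $D_n$ be division multisections on which $f$ is not identically zero, and let $y_n\in D_n(C)$ lie over $s_n\to s$ and have limit $y\in A_s(C)$. Then there are $c_n\in C^\times$ such that $c_nf(y_n)$ has a non-zero limit in the fibre $\cV_y$ over $C$. If $\Gamma=0$, one can take $c_n=1$.
\end{lemma}
\begin{proof}
Over a small polydisc $U\subset S(C)$, the exponential identifies $U\times\mathbb D$ with an open subgroup $\cN\subset A|_U$, where $\mathbb D$ is a polydisc in the Lie algebra $C^g$. Every point of a fibre $A_s(C)$ has a positive multiple in $\cN$. This follows from uniformization, since $C$ has value group $\IQ$ and residue field $\overline{\mathbb{F}}_p$. Replacing $\Gamma$ by a subgroup of finite index does not change the division multisections. After doing so and shrinking $U$, we may assume that all sections in $\Gamma$ lie in $\cN$. Let $\fL\subset\cO(U)^g$ be the $\IQ_p$-span of their logarithms, a finite-dimensional space. Lemma \ref{lem:compact}(a), applied to a sphere in $\fL$, shows that evaluation at $s$ is injective on $\fL$ outside a nowhere dense set. We discard that set.

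By a \emph{chart} we mean a polydisc $U'\subset U$, a coset $\Lambda$ of a lattice in $\fL$, an integer $N\geq1$ and a map $\Theta:\Lambda\times U'\to A$ with
$$N\Theta(\ell,s)=\exp\ell(s).$$
We require $\Theta$ to be rigid analytic on the product of $U'$ with the polydisc whose $\IZ_p$-points are $\Lambda$, and we require $\Theta^*\cV$ to be trivial. Since $[N]$ is finite \'etale, there are countably many charts. For the same reason, whenever $\ell(s)\in\mathbb D$ and $Ny=\exp\ell(s)$, some chart has $\Theta(\ell,s)=y$. For each chart, Lemma \ref{lem:compact}(b) applied to $\ell\mapsto f(\Theta(\ell,\cdot))$ gives a compact set $\cK_\Theta$. We discard the nowhere dense set of zeros of its members.

Let $s$ lie in the remaining residual set, and let $D_n$, $y_n$ and $y$ be as in the statement. Choose $N$ with $Ny\in\cN$, and let $\sigma_n$ be the germ at $s_n$ of the section of $D_n$ through $y_n$. For almost all $n$ the germ $N\sigma_n$ lies in $\cN$. A multiple of it lies in $\Gamma$, so $N\sigma_n=\exp\ell_n$ with $\ell_n\in\fL$. The values $\ell_n(s_n)$ are bounded, and evaluation at $s_n$ converges to the injective evaluation at $s$. So the $\ell_n$ are bounded and have a limit $\ell\in\fL$, which satisfies $Ny=\exp\ell(s)$.

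Take a chart with this $N$ and with $\Theta(\ell,s)=y$. As $[N]$ is injective near $y$, we have $\sigma_n=\Theta(\ell_n,\cdot)$ for almost all $n$. The function $f(\Theta(\ell_n,\cdot))$ is not zero, since $D_n$ is irreducible. Suitable multiples of these functions therefore have a limit $\kappa\in\cK_\Theta$, and $\kappa(s)\neq0$. If $\Gamma=0$, all the $\ell_n$ are zero and no rescaling is needed.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:TV}]
The forms $f_i$ defining $X$ are sections of a relatively ample line bundle $\cL$ on $A$. There are countably many abelian subschemes $B\subset A$. For each of them, let $\rho:A\to A/B$ be the quotient. Since $\cL$ has no higher cohomology on the fibres of $\rho$, the sheaf $\cV=\rho_*\cL$ is a vector bundle with fibres $H^0(\rho^{-1}(y),\cL)$. We view the $f_i$ as sections of $\cV$.

Outside a countable union of proper subvarieties of $S$ we have $\End(A_s)=\End(A/S)$, because the level structure makes all geometric endomorphisms of the generic fibre rational. For such $s$, every abelian subvariety of $A_s$ is the fibre of some $B$. Take $s$ with this property which also satisfies the conclusion of Theorem \ref{thm:cosets}, and that of Lemma \ref{lem:convergent} for all the data $(A/B,\rho\Gamma,\cV,f_i)$. These $s$ form a residual set.

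Let $s_n\to s$, and let $P_n$ be a point over $s_n$ on a division multisection $D_n\not\subset X$. Some $f=f_i$ is not identically zero on $D_n$ for almost all $n$. The limit $P$ of the $P_n$ has Zariski closure $\rho^{-1}(y)$, for some $B$ and some $y\in(A/B)_s(C)$. Thus $\rho(P_n)$ has limit $y$. The section $f$ of $\cV$ is not identically zero on the division multisection $\rho(D_n)$. By Lemma \ref{lem:convergent}, there are $c_n\in C^\times$ such that $c_nf(\rho(P_n))$ has a non-zero limit
$$f_\infty\in H^0(\rho^{-1}(y),\cL).$$
Expanding $f$ in a frame of $\cV$ near $y$, we see that $c_nf(P_n)$ has limit $f_\infty(P)$. This is non-zero, because $P$ is Zariski dense in $\rho^{-1}(y)$. So $P_n\notin X$ for almost all $n$.

It follows that $s$ is not in the closure of $\Sigma(X,\Gamma)$. Such $s$ are dense, which proves Theorem \ref{thm:main}. If $\Gamma=0$ we may take $c_n=1$, so $d(P_n,X)$ cannot tend to $0$. Hence $s$ has a neighbourhood as in Theorem \ref{thm:TV}. The points with such a neighbourhood form an open set, and we have shown that it is dense.
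\end{proof}

\subsection{Special parameters: a counterexample to local uniformity}
The spaces $V_s$ may drop in dimension at special parameters, for instance at a canonical lift. New torsion points can then occur in arbitrarily close fibres.

\begin{proof}[Proof of Proposition \ref{prop:example}]
Let $E_\lambda:y^2=x(x-1)(x-\lambda)$ be the Legendre family over $S=\IP^1\setminus\{0,1,\infty\}$. Let $\lambda_0\in W$ be the parameter of the canonical lift of an ordinary curve $\overline E$ over $k$. Put
$$A_\lambda=E_\lambda\times E_{\lambda_0},\qquad X_\lambda=\{(P,Q)\mid x(P)=x(Q)+1\text{ in }\IP^1\}.$$
If a component of $X_{\lambda_0}$ were a coset, it would be \'etale over both factors. Comparing branch points would give $\{0,1,\lambda_0\}=\{1,2,\lambda_0+1\}$, which is impossible because the sums differ. By Raynaud's theorem, $X_{\lambda_0}$ has finitely many torsion points. In particular, torsion multisections contained in $X$ have bounded order.

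Over $R=W[[\lambda-\lambda_0]]$ the Legendre curve is the universal deformation of $\overline E$. By Serre--Tate theory \cite[\S2]{Kat}, its formal group is $\widehat{\mathbb{G}}_m$, and $R=W[[\theta]]$, where $1+\theta$ is the Serre--Tate parameter and $\theta=0$ corresponds to $\lambda_0$. Explicitly, for a suitable generator $(\alpha_j)$ of $\varprojlim\overline E[p^j](k)$ and any lifts $\hat\alpha_j\in E_\lambda(R)$, the point $\lim_jp^j\hat\alpha_j$ of the formal group is $1+\theta$.

Let $n\geq1$. Choose $\overline Q\in\overline E(k)$ with $x(\overline Q)+1=x(\alpha_n)$, and lift it to a torsion point $Q_n\in E_{\lambda_0}(W)$ of the canonical lift. By Hensel's lemma, $\alpha_n$ lifts to $\sigma\in E_\lambda(R)$ with $x(\sigma)=x(Q_n)+1$. Another lift of $\alpha_n$ is $\lim_jp^{j-n}\hat\alpha_j$, and $\sigma$ differs from it by some $u(\theta)\in\widehat{\mathbb{G}}_m(R)$. Hence
$$p^n\sigma=(1+\theta)\,u(\theta)^{p^n}\quad\text{in }\widehat{\mathbb{G}}_m(R).$$
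The map $\theta\mapsto u(\theta)^{-p^n}-1$ is a contraction of $pW$ with image in $p^{n+1}W$. Its fixed point gives a parameter $\lambda_n\equiv\lambda_0\pmod{p^{n+1}}$ at which $\sigma$ has order $p^n$. So $(\sigma(\lambda_n),Q_n)$ is a torsion point of $X_{\lambda_n}$ of order at least $p^n$. For large $n$ this forces $\lambda_n\neq\lambda_0$ and $\lambda_n\in\Sigma(X,0)$.
\end{proof}

\section{Torsion and division points on families of curves}\label{sec:applications}
To apply Theorem \ref{thm:main}, one has to determine the division multisections contained in $X$. For moduli of curves we take for $S$ a component of the moduli space with level $3$ structure. Its map to the coarse moduli space is continuous, open and surjective on $\Cp$-points, so nowhere density may be checked on $S$.

\subsection{Torsion packets}
Two points of a curve lie in the same \emph{torsion packet} if their difference is torsion in the Jacobian; see \cite{BP}. Corollary \ref{cor:packets} says that on a dense open subset of $M_g(\Cp)$ every packet is a single point.

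\begin{proof}[Proof of Corollary \ref{cor:packets}]
Let $A$ be the universal Jacobian and let $X$ be the image of the map $(P,Q)\mapsto P-Q$. Suppose that a non-zero torsion multisection lies in $X$. Then every curve of genus $g$ has a map to $\IP^1$ of some fixed degree which is totally ramified over $0$ and $\infty$. By the Riemann--Hurwitz formula such a map has at most $2g+2$ branch points. So these curves depend on at most $2g-1<3g-3$ moduli, a contradiction. The curves in question therefore lie in $\Sigma(X,0)$.
\end{proof}

A non-trivial group $\Gamma$ gives a statement about pointed curves.

\begin{corollary}
Let $g\geq3$ and $n\geq1$. For $(Y,x_1,\dots,x_n)$ in a dense open subset of $M_{g,n}(\Cp)$, every non-constant rational function on $Y$ has a zero or a pole at two or more points outside $\{x_1,\dots,x_n\}$.
\end{corollary}
\begin{proof}
Let $X$ be the universal curve, embedded in its Jacobian by $x\mapsto x-x_1$, and let $\Gamma$ be generated by the $x_i-x_1$. Earle and Kra \cite{EK} proved that, for $g\geq3$, the marked points are the only holomorphic sections of the universal curve over the Teichm\"uller space $T_{g,n}$. Choosing an isomorphism $\Cp\cong\mathbb{C}$, we deduce that the only division multisections in $X$ are the $x_i-x_1$.

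Take a parameter outside $\Sigma(X,\Gamma)$ and a principal divisor $mx+\sum a_ix_i$, with $x$ not a marked point. If $m\neq0$, then $x-x_1$ lies on a division multisection. This multisection is contained in $X$, so $x$ is a marked point after all. Thus $m=0$, and the section $\sum a_i(x_i-x_1)$ meets $X$ at the origin. It is therefore contained in $X$, and so is the zero section. Moving the $x_i$ one at a time shows that all the $a_i$ vanish.
\end{proof}

\subsection{Pairs of elliptic curves}
Bogomolov, Fu and Tschinkel \cite{BFT} study the common images in $\IP^1$ of the torsion points of two elliptic curves. We parametrize such configurations by triples $(\lambda,\mu,h)$, where $\lambda$ and $\mu$ are Legendre parameters and $h\in\mathrm{PGL}_2$.

\begin{corollary}
On a dense open set of triples $(\lambda,\mu,h)$ over $\Cp$, the sets $x(E_{\lambda,\mathrm{tors}})$ and $h(x(E_{\mu,\mathrm{tors}}))$ are disjoint.
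\end{corollary}
\begin{proof}
Take $X=\{x(P)=h(x(Q))\}\subset E_\lambda\times E_\mu$. One can vary $h$ while fixing $P$ and $Q$, so $X$ contains no torsion multisection.
\end{proof}

Over $\mathbb{C}$ both sets are dense in $\IP^1$, and an arbitrarily small change of $h$ makes them meet.

\subsection{Further density questions}
Our use of Baire's theorem gives no description of the open set in Theorem \ref{thm:TV}. In particular, for a family defined over $\IQ_p$ it does not show that this set meets $S(\IQ_p)$. We have also not treated semiabelian schemes, whose division points need not stay in a quasi-compact set. Finally, Hecke orbits of proper subvarieties of Shimura varieties are conjectured to be $p$-adically nowhere dense \cite{Fu}. Proposition \ref{prop:scales} relies on the group law of $G$, and we do not know a substitute for it in that setting.

\end{document}
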